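# Demonet's conjecture and the non-rigid region of a tame algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every τ-tilting infinite tame algebra has a lattice point outside its g-vector fan. This is Demonet's conjecture for tame algebras. More precisely, we describe the purely non-rigid region of a tame algebra by explicit piecewise linear equations with integer coefficients. We deduce the conjecture of Brüstle, Smith and Treffinger that tame algebras are τ-tilting tame. We also obtain Enomoto's semibrick conjecture and the stable second brick-Brauer–Thrall conjecture for all tame algebras, and we show that a tame symmetric algebra is tilting-discrete exactly when its Cartan matrix is nonsingular. Finally, we prove Demonet's conjecture for all algebras with two simple modules.

## 1. Introduction

Let $k$ be an algebraically closed field and $A$ a basic $k$-algebra of finite dimension $r$. Modules are finite dimensional, and "tame" includes representation-finite. Let $S_i,P_i,I_i$ ($1\le i\le n$) be the simple, indecomposable projective and indecomposable injective modules. We identify $K_0(\operatorname{proj}A)_{\mathbb R}$ with $\mathbb R^n$ and write $\theta(X)=\theta\cdot\underline{\dim}X$.

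Let $\Sigma\subseteq\mathbb R^n$ be the union of the g-vector cones of the two-term presilting complexes. Then $\Sigma=\mathbb R^n$ if and only if $A$ is τ-tilting finite, if and only if $A$ has finitely many bricks [DIJ, As1]. We consider two problems about the complement of $\Sigma$.

**Demonet's conjecture** [De, Question 3.49]. If $A$ is τ-tilting infinite, then $\mathbb Z^n\not\subseteq\Sigma$.

**The Brüstle–Smith–Treffinger conjecture** ([BST, Conjecture 3.22]; see also [PY, §1]). Every tame algebra is *τ-tilting tame*: the closure of the set of those $\theta$ that admit a nonzero $\theta$-semistable module has measure zero.

### Previous results

Demonet's conjecture implies Enomoto's conjecture [En, Conjecture 5.12] that a brick-infinite algebra has an infinite semibrick [As3]. It also implies the stable second brick-Brauer–Thrall conjecture ([Pf] for $E$-tame algebras, [MP5] in general).

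Among tame algebras, it was known for particular families. The main ones are the special biserial algebras [STV, As2] and, through the corresponding statement on bricks, the biserial algebras [MP3]. The survey [MP4] discusses further cases. It was also known for minimal τ-tilting infinite algebras having a sequence of indecomposable τ-rigid modules whose endomorphism rings grow subquadratically [MP2].

Plamondon and Yurikusa [PY] proved that $\Sigma$ is dense when $A$ is tame. Density neither produces a lattice point in the complement nor shows that the complement has measure zero. For special biserial algebras, Asai [As2] computed the *purely non-rigid region* $R_0$ of Asai and Iyama, recalled in §2. He deduced that, for those algebras, $\mathbb R^n\setminus\Sigma$ lies in countably many hyperplanes.

### New results

For $\theta\in\mathbb R^n$ define $d^+(\theta),d^-(\theta)\in\mathbb R^n$ by
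$$d_i^+(\theta)=\max\{\theta(L): L\subseteq I_i\text{ a submodule}\},\qquad d_i^-(\theta)=\max\{-\theta(Q): Q\text{ a quotient of }P_i\}.$$
Each coordinate is the maximum of finitely many linear forms with integer coefficients.

**Theorem A.** *For a tame algebra $A$ the following are equivalent.*

1. *$A$ is τ-tilting infinite.*
2. *The equation $d^+(\theta)=d^-(\theta)$ has a nonzero solution.*
3. *$\mathbb Z^n\not\subseteq\Sigma$.*
4. *For some $h\in\mathbb Z^n$ there are infinitely many non-isomorphic $h$-stable bricks $B\cong\tau B$ of the same dimension, and this dimension is less than $(2r)^n$.*
5. *$A$ has an infinite set of pairwise Hom-orthogonal bricks.*

Thus Demonet's conjecture, the stable second brick-Brauer–Thrall conjecture and Enomoto's conjecture hold for every tame algebra. Theorem A follows from a structural result.

**Theorem B.** *If $A$ is tame, then $R_0=\{\theta\in\mathbb R^n: d^+(\theta)=d^-(\theta)\}$. In particular, $R_0$ is a finite union of rational polyhedral cones.*

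**Theorem C.** *Let $A$ be tame. Then rational points are dense in $\mathbb R^n\setminus\Sigma$. Every vector with $\mathbb Q$-linearly independent coordinates lies in the interior of a maximal g-vector cone. In particular, the Brüstle–Smith–Treffinger conjecture is true.*

**Corollary D.** *If $A$ is tame and weakly symmetric, then $R_0$ is the kernel of the Cartan matrix. Hence $A$ is τ-tilting finite if and only if this matrix is nonsingular. For tame symmetric algebras, τ-tilting finiteness is a derived invariant and is equivalent to tilting-discreteness.*

The finiteness criterion was known for Brauer graph algebras [AAC] and for symmetric algebras of polynomial growth [MW]. Necessity of the condition holds without tameness [Hi].

**Theorem E.** *Demonet's conjecture holds for every algebra with $n=2$, tame or wild.*

We do not settle Demonet's conjecture for wild algebras with $n\ge3$.

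### Method

The starting point is an idea of Mousavand and Paquette [MP1, Theorem 4.3]. They showed that annihilators stabilize along infinite families of τ-rigid modules, so that over a minimal τ-tilting infinite algebra almost all τ-rigid modules are faithful, hence partial tilting. The dimension vector of a partial tilting module is a linear function of its g-vector.

In §2 we remove the minimality assumption. Over any algebra only finitely many annihilators occur, and the dimension vectors of $M$ and $\tau M$ are the piecewise linear functions $d^+$ and $d^-$ of the g-vector. This gives a piecewise quadratic form $q$ with integer coefficients, positive on $\Sigma\setminus\{0\}$. In the spirit of [MP2], we then look for zeros of $q$ at limit points of the fan.

The main new ingredient, in §3, is a bound valid over every tame algebra. If $M$ is indecomposable and $\operatorname{Hom}(Y,\tau M)=0$, then $\dim\operatorname{Hom}(Y,M)$ is bounded independently of $M$. This forces $q$ to vanish at the limit points, and the zeros of a nonnegative integral piecewise quadratic form are limits of rational zeros.

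## 2. Dimension vectors as functions of g-vectors

In this section $A$ is arbitrary. We write $\hom$ for $\dim\operatorname{Hom}$, $D$ for the $k$-dual and $\nu$ for the Nakayama functor.

For a two-term complex of projectives $U=(f\colon P^{-1}\to P^0)$ put
$$g_U=[P^0]-[P^{-1}],\qquad C_U=\operatorname{coker}f,\qquad K_U=\ker\nu f .$$
For any module $X$, the map $\operatorname{Hom}(f,X)$ has kernel $\operatorname{Hom}(C_U,X)$ and cokernel $D\operatorname{Hom}(X,K_U)$. Hence
$$g_U(X)=\hom(C_U,X)-\hom(X,K_U). \tag{1}$$
In particular, for every submodule $L$ and every quotient $Q$ of $X$,
$$g_U(L)\le\hom(C_U,X),\qquad -g_U(Q)\le\hom(X,K_U). \tag{2}$$

In the homotopy category, $\operatorname{Hom}(U,V[1])\cong D\operatorname{Hom}(C_V,K_U)$. So $U$ is presilting exactly when $\operatorname{Hom}(C_U,K_U)=0$. All presilting and silting complexes below are two-term. We use these standard facts from [AIR, DIJ].

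- An indecomposable presilting complex is either the minimal presentation of an indecomposable τ-rigid module $M$, with $(C_U,K_U)=(M,\tau M)$, or some $P_i[1]$, with $(C_U,K_U)=(0,I_i)$.
- A presilting complex is determined by its g-vector and is a summand of a silting complex.
- A basic silting complex has $n$ indecomposable summands, whose g-vectors form a basis of $\mathbb Z^n$. Each summand can be exchanged for a different one by mutation.
- The g-vectors of the summands of a presilting complex lie in a common closed orthant. The cones $\operatorname{cone}(U)$ that they span form a simplicial fan.

Let $\operatorname{cone}^\circ(U)$ denote the relative interior, with $\operatorname{cone}^\circ(0)=\{0\}$.

Following [BKT], let $\mathcal T_\theta$ (resp. $\overline{\mathcal T}_\theta$) consist of the modules all of whose nonzero quotients $Q$ satisfy $\theta(Q)>0$ (resp. $\ge0$). Let $\mathcal F_\theta$ (resp. $\overline{\mathcal F}_\theta$) consist of the modules all of whose nonzero submodules $L$ satisfy $\theta(L)<0$ (resp. $\le0$). Considering the image of a map gives
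$$\operatorname{Hom}(\mathcal T_\theta,\overline{\mathcal F}_\theta)=0=\operatorname{Hom}(\overline{\mathcal T}_\theta,\mathcal F_\theta). \tag{3}$$
The $\theta$-semistable modules are those in $\overline{\mathcal T}_\theta\cap\overline{\mathcal F}_\theta$.

Define the continuous functions
$$\delta(\theta)=d^+(\theta)-d^-(\theta),\qquad q(\theta)=\theta\cdot\delta(\theta).$$

**Lemma 2.1.** *Let $U=\bigoplus_j U_j$ be basic presilting with each $U_j$ indecomposable. Write $g_j,C_j,K_j$ for the data of $U_j$, and let $\theta=\sum a_jg_j$ with $a_j\ge0$.*

*(a) We have $C_j\in\overline{\mathcal T}_\theta$ and $K_j\in\overline{\mathcal F}_\theta$. If $a_j>0$, then $C_j\in\mathcal T_\theta$ and $K_j\in\mathcal F_\theta$.*

*(b) For every module $X$,*
$$\max_{L\subseteq X}\theta(L)=\sum a_j\hom(C_j,X),\qquad \max_{X\twoheadrightarrow Q}(-\theta(Q))=\sum a_j\hom(X,K_j).$$

*(c) We have $d^+(\theta)=\sum a_j\,\underline{\dim}\,C_j$ and $d^-(\theta)=\sum a_j\,\underline{\dim}\,K_j$.*

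*(d) We have $q(\theta)\ge\sum a_j^2$.*

*Proof.* (a) A quotient $Q$ of $C_j$ satisfies $\operatorname{Hom}(Q,K_U)=0$. By (1), $\theta(Q)=\sum_i a_i\hom(C_i,Q)$, which is at least $a_j$ if $Q\neq0$. The claim for $K_j$ is dual.

(b) The inequalities $\le$ follow from (2). Let $L$ be the sum of the images of all maps $C_U\to X$. Then $\operatorname{Hom}(L,K_U)=0$ and $\hom(C_j,L)=\hom(C_j,X)$. So $L$ gives equality in the first formula. The second formula is dual.

(c) Take $X=I_i$ in the first formula of (b), and $X=P_i$ in the second.

(d) By (c) and (1),
$$q(\theta)=\sum_{i,j}a_ia_j\big(\hom(C_i,C_j)+\hom(K_j,K_i)\big).$$
For each $j$, at least one of $C_j,K_j$ is nonzero. ∎

Parts (a) and (b) are known; compare [BST] and Fei's tropical F-polynomials [Fei].

**Remark 2.2.** Part (b) is a general form of the stabilization of annihilators in [MP1]. Let $M$ be τ-rigid with g-vector $g$. The trace of $M$ in $DA$ is $D(A/\operatorname{ann}M)$. By (1) and the proof of (b), it is the smallest submodule of $DA$ on which $g$ is maximal. It therefore depends only on which of the finitely many dimension vectors of submodules of $DA$ maximize $g$. Hence the τ-rigid modules over any algebra have only finitely many annihilators. If $A$ is minimal τ-tilting infinite, each nonzero annihilator belongs to finitely many basic τ-rigid modules, which recovers [MP1, Theorem 4.3].

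For presilting $U$ put
$$\mathcal N_U=\{\theta: C_U\in\mathcal T_\theta,\ K_U\in\mathcal F_\theta\},\qquad \mathcal D_U=\{\theta: C_U\in\overline{\mathcal T}_\theta,\ K_U\in\overline{\mathcal F}_\theta\}.$$
The set $\mathcal N_U$ is open, and $\mathcal D_U$ is a closed rational polyhedral cone. Lemma 2.1(a) gives
$$\operatorname{cone}^\circ(U)+\mathcal D_U\subseteq\mathcal N_U. \tag{4}$$
The *purely non-rigid region* (see [As2]) is
$$R_0=\mathbb R^n\setminus\bigcup_{U\ne0}\mathcal N_U .$$

**Lemma 2.3.** *Let $U$ be presilting, $V$ basic silting and $\theta\in\operatorname{cone}(V)\cap\mathcal N_U$. Then every indecomposable summand of $U$ is a summand of $V$, and its coefficient in $\theta$ is positive.*

*Proof.* By Lemma 2.1(a) and (3), $\operatorname{Hom}(C_U,K_V)=0=\operatorname{Hom}(C_V,K_U)$. So $U\oplus V$ is presilting, and $U\in\operatorname{add}V$.

Suppose a summand $U_1$ of $U$ has coefficient zero. Then $\theta$ also lies in the cone of the mutation of $V$ at $U_1$. That mutation does not contain $U_1$, contradicting the first paragraph. ∎

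## 3. A uniform bound over tame algebras

In this section $A$ is tame. We first record the usual bound on the number of parameters.

**Lemma 3.1.** *Let $x\mapsto N(x)$ be a morphism from $\mathbb A^p$ to the variety of $d$-dimensional $A$-modules. Suppose each set $\{x':N(x')\cong N(x)\}$ has dimension at most $e$. Then $p\le d+e$.*

*Proof.* The indecomposables of dimension at most $d$ are covered by finitely many one-parameter families and finitely many further modules. A $d$-dimensional module has at most $d$ indecomposable summands. So there are finitely many algebraic families $Z_s(t)$, with $t\in\mathbb A^{d_s}$ and $d_s\le d$, that contain every $d$-dimensional module up to isomorphism.

The set $\Gamma_s=\{(x,t):N(x)\cong Z_s(t)\}$ is constructible. Its fibres over $\mathbb A^{d_s}$ have dimension at most $e$, so $\dim\Gamma_s\le d+e$. The projections of the finitely many $\Gamma_s$ cover $\mathbb A^p$. ∎

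**Proposition 3.2.** *Let $M$ be indecomposable, and let $Y\ne0$ satisfy $\operatorname{Hom}(Y,\tau M)=0$. Then $Y^5$ does not embed in $M$.*

*Proof.* Suppose it does. We will realize the five subspace problem among quotients of powers of $M$.

*Step 1: reduction to a brick.* Choose a nonzero endomorphism of $Y$ whose image $Y_0$ has least dimension. For any nonzero $\psi\in\operatorname{End}Y_0$, the composite $Y\twoheadrightarrow Y_0\xrightarrow{\psi}Y_0\hookrightarrow Y$ is nonzero, so $\psi$ is bijective. Thus $Y_0$ is a brick, and it is both a quotient and a submodule of $Y$. Replacing $Y$ by $Y_0$, we may assume $\operatorname{End}Y=k$. The Auslander–Reiten formula gives $\operatorname{Ext}^1(M,Y)=0$.

*Step 2: an invariant flag.* The algebra $E=\operatorname{End}M$ is local with residue field $k$. So $H=\operatorname{Hom}(Y,M)$ has a complete flag $0=H_0\subset H_1\subset\cdots$ with $(\operatorname{rad}E)H_t\subseteq H_{t-1}$.

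The components of the embedding $Y^5\to M$ span a five-dimensional subspace of $H$. Choose a basis $\varphi_1,\dots,\varphi_5$ of this subspace with
$$\varphi_j\in H_{t_j}\setminus H_{t_j-1},\qquad t_1<\dots<t_5 .$$
The map $(\varphi_1,\dots,\varphi_5)\colon Y^5\to M$ is still injective.

*Step 3: a family of modules.* Let $V=k^b\oplus k^b$. For a tuple $x=(x_1,\dots,x_5)$ of $b\times b$ matrices, let $G_j(x)\subset V$ be the graph of $x_j$. Put
$$W(x)=\bigoplus_{j=1}^5\varphi_j(Y)\otimes G_j(x)\subseteq M\otimes V,\qquad N(x)=(M\otimes V)/W(x).$$
The subspaces $W(x)$ have a common vector space complement, since the graphs do. Thus $x\mapsto N(x)$ is a morphism from $\mathbb A^{5b^2}$ to a variety of modules of dimension $d\le2b\dim M$. We have $W(x)\cong Y^{5b}$, and since $\operatorname{End}Y=k$,
$$\operatorname{Hom}(Y,W(x))=\bigoplus_j\varphi_j\otimes G_j(x)\subseteq H\otimes V. \tag{5}$$

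*Step 4: isomorphisms in the family.* Let $\alpha\colon N(x)\to N(x')$ be an isomorphism. Since $\operatorname{Ext}^1(M,Y)=0$, the maps $\alpha$ and $\alpha^{-1}$ lift to elements $u$ and $u'$ of $\operatorname{End}_A(M\otimes V)=E\otimes\operatorname{End}_kV$. Let $\bar u,\bar u'\in\operatorname{End}_kV$ be their reductions modulo $\operatorname{rad}E$.

The map $u'u-1$ factors through $W(x)\cong Y^{5b}$. As $\dim Y<\dim M$, the module $M$ is not a summand of $Y^{5b}$. Hence all matrix entries of $u'u-1$ lie in $\operatorname{rad}E$. So $\bar u'\bar u=1$, and $\bar u$ is invertible.

Let $v\in G_j(x)$. Since $u(W(x))\subseteq W(x')$, equation (5) gives
$$u\circ(\varphi_j\otimes v)=\sum_i\varphi_i\otimes v_i\qquad\text{with }v_i\in G_i(x').$$
By Step 2, the left side is congruent to $\varphi_j\otimes\bar uv$ modulo $H_{t_j-1}\otimes V$. Therefore $v_i=0$ for $i>j$, and $v_j=\bar uv$. It follows that $\bar uG_j(x)=G_j(x')$ for all $j$.

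*Step 5: counting parameters.* By Step 4, the tuples $(G_j(x'))_j$ with $N(x')\cong N(x)$ lie in one $\operatorname{GL}(V)$-orbit, which has dimension at most $4b^2$. Lemma 3.1 gives $5b^2\le 2b\dim M+4b^2$. This is false for $b>2\dim M$. ∎

**Theorem 3.3.** *If $M$ is indecomposable and $\operatorname{Hom}(Y,\tau M)=0$, then*
$$\hom(Y,M)\le 9r(\dim Y)^3 .$$

*Proof.* We use induction on $y=\dim Y$, the case $y=0$ being trivial. The hypothesis passes to quotients of $Y$.

Choose a submodule $W\cong Y^m$ of $M$ with $m$ maximal. By Proposition 3.2, $0\le m\le4$. Let $\bar H$ be the image of $\operatorname{Hom}(Y,M)$ in $\operatorname{Hom}(Y,M/W)$. Then
$$\hom(Y,M)\le\dim\bar H+\hom(Y,W)\le\dim\bar H+4y^2 .$$

By maximality of $m$, no element of $\bar H$ is injective. So each element vanishes on a simple submodule $S\subseteq Y$. Simple modules are one-dimensional, so these $S$ form a closed subset of $\mathbb P(Y)$, of dimension at most $y-1$.

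Fix $S$. The first syzygy of $Y/S$ has dimension at most $ry$, so $\dim\operatorname{Ext}^1(Y/S,W)\le4ry^2$. By induction,
$$\hom(Y/S,M/W)\le\hom(Y/S,M)+\dim\operatorname{Ext}^1(Y/S,W)\le9r(y-1)^3+4ry^2 .$$
The variety of pairs $(S,\varphi)$ with $\varphi\in\bar H$ and $\varphi(S)=0$ maps onto $\bar H$. Hence
$$\hom(Y,M)\le (y-1)+9r(y-1)^3+4ry^2+4y^2\le 9r\big((y-1)^3+y^2\big)\le9ry^3 .\qquad∎$$

**Corollary 3.4.** *Let $U$ be an indecomposable presilting complex and $Y$ a module.*

*(a) If $\operatorname{Hom}(Y,K_U)=0$, then $\hom(Y,C_U)\le9r(\dim Y)^3$.*

*(b) If $\operatorname{Hom}(C_U,Y)=0$, then $\hom(K_U,Y)\le9r(\dim Y)^3$.*

*Proof.* If $C_U\neq0$, it is indecomposable and $\tau C_U=K_U$, so (a) is Theorem 3.3. If $K_U\ne0$, it is indecomposable and $\tau^{-1}K_U=C_U$, so (b) is Theorem 3.3 for the tame algebra $A^{\mathrm{op}}$. ∎

## 4. The purely non-rigid region

In this section $A$ is tame. For $g\in\mathbb Z^n$, write $g=[P^{g_+}]-[P^{g_-}]$ with no common summands, and put $\operatorname{PHom}(g)=\operatorname{Hom}(P^{g_-},P^{g_+})$. We view its elements as two-term complexes. We use two published results.

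**Density** [PY, Theorem 4.1]. *The set $\Sigma$ is dense in $\mathbb R^n$.*

**Generic decomposition** ([GLFS] and [PY, Theorem 3.8], based on [CB, DF]). *For each $g\in\mathbb Z^n$ there are a presilting complex $U$ and vectors $h_1,\dots,h_s\in\mathbb Z^n$, with $s\ge0$, such that:*

- *a general $f\in\operatorname{PHom}(g)$ is isomorphic to $U\oplus f_1\oplus\dots\oplus f_s$, with $f_l$ general in $\operatorname{PHom}(h_l)$;*
- *the general elements of $\operatorname{PHom}(h_l)$ are minimal presentations of bricks $B\cong\tau B$, and infinitely many isomorphism classes of bricks occur;*
- *$\operatorname{Hom}(f,f'[1])=0$ for a general pair $(f,f')\in\operatorname{PHom}(g)^2$.*

The last statement holds because the generic value of $\operatorname{Hom}(-,-[1])$ vanishes on every pair of summands, including a summand paired with itself.

By density and Lemma 2.1(d),
$$q\ge0\text{ on }\mathbb R^n,\qquad q>0\text{ on }\Sigma\setminus\{0\}. \tag{6}$$

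For $\theta=\sum a_jg_j\in\Sigma$ as in Lemma 2.1, put $\mu(\theta)=\sum a_j$. Call $\xi\in\mathbb R^n$ *diffuse* if it is the limit of a sequence $\theta_m\in\Sigma$ with $\mu(\theta_m)\to0$.

**Proposition 4.1.** *If $\xi$ is diffuse, then $q(\xi)=0$.*

*Proof.* Write $\theta_m=\sum_j a_{mj}\,g_{U_{mj}}$ as in Lemma 2.1, with $\theta_m\to\xi$ and $\mu(\theta_m)\to0$.

Fix $\eta=\sum_l b_l\,g_{V_l}\in\Sigma$, written in the same way, with $\eta_i<\xi_i$ for all $i$. For large $m$, every coordinate of $\theta_m-\eta$ is positive. Then
$$C_{V_l}\in\overline{\mathcal T}_\eta\subseteq\mathcal T_{\theta_m},\qquad K_{U_{mj}}\in\overline{\mathcal F}_{\theta_m}.$$
So $\operatorname{Hom}(C_{V_l},K_{U_{mj}})=0$ by (3). By (1) and Corollary 3.4(a),
$$\eta(C_{U_{mj}})\le\sum_l b_l\hom(C_{V_l},C_{U_{mj}})\le 9r\sum_l b_l(\dim C_{V_l})^3=:c_\eta .$$
The constant $c_\eta$ is independent of $m$ and $j$. Lemma 2.1(c) now gives
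$$\eta\cdot d^+(\theta_m)\le c_\eta\,\mu(\theta_m).$$
Letting $m\to\infty$, we get $\eta\cdot d^+(\xi)\le0$. By density, such $\eta$ exist arbitrarily close to $\xi$. Hence $\xi\cdot d^+(\xi)\le0$.

Now take instead $\eta\in\Sigma$ with $\eta_i>\xi_i$ for all $i$. For large $m$ we have $K_{V_l}\in\overline{\mathcal F}_\eta\subseteq\mathcal F_{\theta_m}$ and $C_{U_{mj}}\in\overline{\mathcal T}_{\theta_m}$. So $\operatorname{Hom}(C_{U_{mj}},K_{V_l})=0$. By (1) and Corollary 3.4(b),
$$-\eta(K_{U_{mj}})\le\sum_l b_l\hom(K_{U_{mj}},K_{V_l})\le9r\sum_l b_l(\dim K_{V_l})^3 .$$
The same two limits give $-\xi\cdot d^-(\xi)\le0$.

Adding the two inequalities gives $q(\xi)\le0$, and (6) gives equality. ∎

The next lemma is a form of the Asai–Iyama decomposition described in [As2].

**Lemma 4.2.** *Every $\theta\in\mathbb R^n$ can be written as $\theta=u+\xi$, where $u\in\operatorname{cone}^\circ(U)$ for a presilting complex $U$, possibly zero, and $\xi\in\mathcal D_U$ is diffuse.*

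*Proof.* By density, $\theta$ is the limit of vectors $\theta_m=\sum_{j=1}^n a_{mj}\,g_{U_{mj}}$, where $\bigoplus_jU_{mj}$ is basic silting and $a_{mj}\ge0$. For each $m$ the g-vectors lie in one orthant, so
$$\|\theta_m\|_1=\sum_j a_{mj}\|g_{U_{mj}}\|_1 .$$
In particular the $a_{mj}$ are bounded. Pass to a subsequence with $a_{mj}\to a_j$ for all $j$.

If $a_j>0$, the integer vectors $g_{U_{mj}}$ are bounded. Passing to a further subsequence, we may assume $U_{mj}=U_j$ is constant for these $j$. Put
$$U=\bigoplus_{a_j>0}U_j,\qquad u=\sum_{a_j>0} a_jg_{U_j},\qquad \xi_m=\sum_{a_j=0}a_{mj}\,g_{U_{mj}} .$$
Then $\xi_m\to\xi:=\theta-u$ and $\mu(\xi_m)\to0$. By Lemma 2.1(a), each $\xi_m$ lies in the closed set $\mathcal D_U$, and so does $\xi$. ∎

**Lemma 4.3.** *Let $g\in\mathbb Z^n$ satisfy $q(g)=0$. Then the presilting part $U$ of its generic decomposition is zero, and $\delta(g)=0$.*

*Proof.* Choose a dense open set $O\subseteq\operatorname{PHom}(g)$ on which the generic decomposition holds and the dimension vectors of $C_f$ and $K_f$ are constant. We first show that
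$$d^+(g)=\underline{\dim}\,C_f,\qquad d^-(g)=\underline{\dim}\,K_f\qquad(f\in O). \tag{7}$$

Fix $i$ and $m>\dim I_i$. Choose $p_1,\dots,p_m\in O$ with $\operatorname{Hom}(C_{p_a},K_{p_b})=0$ for all $a\ne b$. This is possible because these are finitely many dense open conditions. Let $L_b\subseteq I_i$ be the sum of the images of all maps $C_{p_a}\to I_i$ with $a\le b$, and let $L_0=0$.

For some $b$ we have $L_b=L_{b-1}$. Then $\operatorname{Hom}(L_b,K_{p_b})=0$, so (1) gives
$$g(L_b)=\hom(C_{p_b},L_b)=\hom(C_{p_b},I_i).$$
Together with (2), this proves the first equality in (7). The second is dual.

Each brick summand satisfies $B\cong\tau B$, so (7) gives
$$\delta(g)=\underline{\dim}\,C_U-\underline{\dim}\,K_U .$$
Take a general pair $f,f'\in O$. Since $U$ is a summand of $f'$, we have $\operatorname{Hom}(C_U,K_f)=0=\operatorname{Hom}(C_f,K_U)$. By (1),
$$0=q(g)=g(C_U)-g(K_U)=\hom(C_f,C_U)+\hom(K_U,K_f).$$
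Since $U$ is also a summand of $f$, this forces $C_U=K_U=0$. Hence $U=0$ and $\delta(g)=0$. ∎

We now cut $\mathbb R^n$ into domains of linearity of $d^\pm$. For signs $\epsilon_i\in\{\pm1\}$, submodules $L_i\subseteq I_i$ and quotients $Q_i$ of $P_i$, let
$$\sigma=\{\theta:\ \epsilon_i\theta_i\ge0,\ \ d_i^+(\theta)=\theta(L_i),\ \ d_i^-(\theta)=-\theta(Q_i)\ \text{ for all }i\}. \tag{8}$$
This set depends only on the signs and on the dimension vectors of the $L_i$ and $Q_i$. So we obtain finitely many pointed rational polyhedral cones, and they cover $\mathbb R^n$. On each $\sigma$, the map $\delta$ is given by an integer matrix, and $q$ agrees with an integral quadratic form $q_\sigma$.

**Theorem 4.4.** *For $\theta\in\mathbb R^n$ the following are equivalent:*

*(a) $\theta\in R_0$;  (b) $\theta$ is diffuse;  (c) $q(\theta)=0$;  (d) $\delta(\theta)=0$.*

*Proof.* (a)⇒(b). Write $\theta=u+\xi$ as in Lemma 4.2. By (4), $\theta\in\mathcal N_U$. So $U=0$ and $\theta=\xi$.

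(b)⇒(c). This is Proposition 4.1.

(c)⇒(a). Suppose $\theta\in\mathcal N_U$ with $U\neq0$. Passing to a summand, we may assume $U$ is indecomposable. As $\mathcal N_U$ is open, it contains $\theta-\varepsilon g_U$ for some $\varepsilon>0$. Choose $\eta_m\in\Sigma\cap\mathcal N_U$ converging to this point. By Lemma 2.3, $\eta_m+\varepsilon g_U$ lies in $\Sigma$ and has coefficient at least $\varepsilon$ at $U$. Lemma 2.1(d) and continuity give $q(\theta)\ge\varepsilon^2>0$.

(c)⇒(d). Choose a cone $\sigma$ as in (8) containing $\theta$. Let $\rho$ be the face of $\sigma$ having $\theta$ in its relative interior, and let $F$ be the linear span of $\rho$. This is a rational subspace.

By (6), $q_\sigma|_F$ has a local minimum at $\theta$, so its derivative vanishes there. Thus $\theta$ lies in the radical $F_0$ of the symmetric bilinear form associated with $q_\sigma|_F$. The subspace $F_0$ is rational, and $q_\sigma$ vanishes on it. Hence $\theta$ is a limit of rational points of $F_0\cap\rho$, and $q$ vanishes at these points. By Lemma 4.3 and homogeneity, $\delta$ vanishes at them too. By continuity, $\delta(\theta)=0$.

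(d)⇒(c). This is immediate. ∎

**Proof of Theorem B.** The equality is (a)⇔(d) in Theorem 4.4. It shows that $R_0$ is the union of the finitely many rational polyhedral cones $\sigma_0=\{\theta\in\sigma:\delta(\theta)=0\}$. ∎

## 5. Proofs of Theorems A and C and Corollary D

**Proof of Theorem A.**

(1)⇒(2). Take infinitely many distinct indecomposable presilting complexes. Their g-vectors $g_m$ are distinct, so $\|g_m\|_1\to\infty$. The unit vectors $\theta_m=g_m/\|g_m\|_1$ satisfy $\mu(\theta_m)=1/\|g_m\|_1\to0$. Any accumulation point is nonzero and diffuse. By Theorem 4.4, it solves $d^+=d^-$.

(2)⇒(3) and (4). Some cone $\sigma_0$ is nonzero. It is pointed, so it has an extremal ray. The line through this ray is cut out by $n-1$ independent integral linear forms. These are taken from
$$\theta_i,\qquad \theta(L_i)-\theta(L),\qquad \theta(Q_i)-\theta(Q),\qquad \theta(L_i)+\theta(Q_i),$$
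where $L$ runs over submodules of $I_i$ and $Q$ over quotients of $P_i$. Each form has Euclidean norm at most $2r$. By Cramer's rule and Hadamard's inequality, the ray contains a lattice point $g\ne0$ with all $|g_i|\le(2r)^{n-1}$.

Since $q(g)=0$, (6) shows that $g\notin\Sigma$. This proves (3).

By Lemma 4.3, the generic decomposition of $g$ has no presilting part. So it has a summand $h=h_1$. This gives infinitely many bricks $B\cong\tau B$ with g-vector $h$ and a common dimension, which is at most
$$\dim P^{g_+}\le r(2r)^{n-1}<(2r)^n .$$
These bricks are $h$-stable, as in [CKW, Lemma 2.5]. Indeed, (1) gives $h(B)=0$. For $0\ne L\subsetneq B$ we have $\operatorname{Hom}(B,L)=0$, so $h(L)=-\hom(L,B)<0$. This proves (4).

(4)⇒(5). Non-isomorphic $h$-stable modules are Hom-orthogonal.

(5)⇒(1). A τ-tilting finite algebra has finitely many bricks [DIJ].

(3)⇒(1). If $A$ is τ-tilting finite, then $\Sigma$ is closed and dense, so $\Sigma=\mathbb R^n$. ∎

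**Proof of Theorem C.** For a presilting complex $U$ and a nonzero cone of the form $\gamma=\sigma_0\cap\mathcal D_U$, put
$$X(U,\gamma)=\operatorname{cone}^\circ(U)+(\gamma\setminus\{0\}).$$
We claim that
$$\mathbb R^n\setminus\Sigma=\bigcup_{U,\gamma}X(U,\gamma). \tag{9}$$
The inclusion $\subseteq$ follows from Lemma 4.2 and Theorem 4.4.

For the converse, let $u\in\operatorname{cone}^\circ(U)$ and $0\ne\xi\in\gamma$, and suppose $u+\xi\in\operatorname{cone}(V)$ with $V$ basic silting. By (4), $\xi+tu\in\mathcal N_U$ for all $t>0$. By Lemma 2.3, $U\in\operatorname{add}V$.

Consider the coordinates of $\xi+tu$ in the basis given by $V$. Those at summands outside $U$ are nonnegative and independent of $t$. Those at summands of $U$ are positive at $t=1$. If one of the latter vanished for some $t\in(0,1)$, the largest such $t$ would contradict Lemma 2.3. Letting $t\to0$ gives $\xi\in\operatorname{cone}(V)$. But $\xi\neq0$ and $q(\xi)=0$, contradicting (6). This proves (9).

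Both $\operatorname{cone}(U)$ and $\gamma$ are rational polyhedral cones, so rational points are dense in each $X(U,\gamma)$. This gives the first assertion.

If $\operatorname{cone}(U)$ and $\gamma$ together spanned $\mathbb R^n$, then $X(U,\gamma)$ would have an interior point. By (9), this contradicts the density of $\Sigma$. So each $X(U,\gamma)$ lies in a rational hyperplane. The same is true of each non-maximal g-vector cone. Hence a vector lying on no rational hyperplane is in the interior of a maximal cone. This is the second assertion.

Finally, let $\theta$ be interior to a maximal cone with generators $g_1,\dots,g_n$, and let $Z$ be $\theta$-semistable. By Lemma 2.1(a), (3) and (1), we have $g_j(Z)=0$ for all $j$. So $Z=0$. The interiors of the maximal cones are open, so they miss the closure of the set of weights having a nonzero semistable module. That closure therefore lies in the union of the countably many rational hyperplanes, and has measure zero. ∎

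**Proof of Corollary D.** If $A$ is weakly symmetric, then $P_i\cong I_i$. For $L\subseteq P_i$ we have $-\theta(P_i/L)=\theta(L)-\theta(P_i)$. Taking maxima gives $d_i^-(\theta)=d_i^+(\theta)-\theta(P_i)$. So $\delta(\theta)=(\theta(P_i))_i$ is the Cartan matrix applied to $\theta$. The first two assertions follow from Theorems B and A.

Now let $A$ be tame and symmetric, and let $A'$ be a basic algebra derived equivalent to it. Then $A'$ is symmetric [Ri2] and stably equivalent to $A$ [Ri1]. Stable equivalence preserves tameness [Kr], so $A'$ is tame. The two Cartan matrices are congruent over $\mathbb Z$. Hence $A'$ is τ-tilting finite if and only if $A$ is.

By [AM, Corollary 2.11], a symmetric algebra is tilting-discrete if all algebras derived equivalent to it are τ-tilting finite. Conversely, a tilting-discrete symmetric algebra is τ-tilting finite, because its silting complexes are tilting. ∎

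Tameness cannot be dropped from Theorem B or from the criterion in Theorem A(2). A τ-tilting infinite group algebra is symmetric and has a nonsingular Cartan matrix; see [Hi].

## 6. Algebras with two simple modules

Here $A$ is arbitrary. The argument is a Euclidean algorithm.

**Proposition 6.1.** *Let $g,h\in\mathbb Z^n$, and suppose $ag+bh\in\Sigma$ for all integers $a,b\ge0$. Then $\mathbb R_{\ge0}g+\mathbb R_{\ge0}h$ is covered by finitely many g-vector cones.*

*Proof.* For a lattice point $v\in\Sigma$, let $U_v$ be the presilting complex with g-vector $v$. Write
$$e(U,V)=\dim\operatorname{Hom}(U,V[1])=\hom(C_V,K_U).$$
Let $W$ and $Z$ be two-term complexes with $g_W=v$. By Lemma 2.1(b) and (2),
$$e(U_v,Z)\le e(W,Z),\qquad e(Z,U_v)\le e(Z,W). \tag{10}$$

We use induction on $\kappa(g,h)=e(U_g,U_h)+e(U_h,U_g)$. If $\kappa(g,h)=0$, then $U_g\oplus U_h$ is presilting and one cone suffices.

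Otherwise, after exchanging $g$ and $h$ if necessary, there is a triangle
$$U_g\to W\to U_h\xrightarrow{\ \zeta\ }U_g[1],\qquad\zeta\ne0 .$$
Here $W$ is a two-term complex with $g_W=g+h$. Since $U_g$ and $U_h$ are presilting, the long exact sequences give
$$e(U_g,W)\le e(U_g,U_h),\qquad e(W,U_h)\le e(U_g,U_h).$$
They also show that $\operatorname{Hom}(W,U_g[1])$ and $\operatorname{Hom}(U_h,W[1])$ are quotients of $\operatorname{Hom}(U_h,U_g[1])/k\zeta$. So
$$e(W,U_g)<e(U_h,U_g),\qquad e(U_h,W)<e(U_h,U_g).$$
By (10), both $\kappa(g,g+h)$ and $\kappa(g+h,h)$ are smaller than $\kappa(g,h)$. The induction hypothesis applies to these two pairs, and their cones cover the cone of $(g,h)$. ∎

**Proof of Theorem E.** Suppose $n=2$ and $\mathbb Z^2\subseteq\Sigma$. Applying Proposition 6.1 to the four quadrants shows that finitely many cones of the fan cover $\mathbb R^2$. So the fan is finite, and $A$ is τ-tilting finite. ∎

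By [MP5, Theorem A], a lattice point outside $\Sigma$ yields infinitely many stable bricks with a common weight and dimension vector. So the stable second brick-Brauer–Thrall conjecture and Enomoto's conjecture also hold whenever $n=2$.
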